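\documentclass[10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ntn}[thm]{Notation}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\tr}{{\mathrm{tr}}}

\title[Noncommutative Bernoulli shifts]{Noncommutative Bernoulli shifts
with the same entropy are conjugate}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass{Primary 46L40, 46L55; Secondary 37A35.}

\begin{document}

\begin{abstract}
We prove that two Connes--St{\o}rmer Bernoulli shifts of the hyperfinite
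${\mathrm{II}}_1$~factor are conjugate if and only if they have the same
entropy. This is the noncommutative form of Ornstein's isomorphism
theorem. It holds for every countably infinite amenable group, and it comes
from a genericity statement: when the entropies agree, the conjugacies form
a dense $G_{\delta}$-set in a compact space of joinings.

We also prove that one Bernoulli shift embeds in another exactly when its
entropy is no larger. Finally, we classify up to conjugacy the tensor shifts
over all injective tracial von Neumann algebras with separable predual. The
complete invariant is a pair of numbers.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}\label{Sec:Intro}

Let $G$ be a countably infinite amenable group. Let $p = (p_1, \ldots, p_n)$,
with $n \geq 2$, be a strictly positive probability vector, and let
$\varphi$ be the state on $M_n$ whose density matrix is diagonal with these
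entries. The centralizer of the product state on
$\bigotimes_G (M_n, \varphi)$ is the hyperfinite
${\mathrm{II}}_1$~factor~$R$. The shift restricts to an action of $G$ on this
centralizer, the \emph{Connes--St{\o}rmer Bernoulli shift} with
weights~$p$. When $p$ is uniform, it is the \emph{$n$-shift} on
$\bigotimes_G M_n$. Put $H (p) = - \sum_j p_j \log p_j$. We obtain the
following results.
\begin{enumerate}
\item\label{I1}
The Bernoulli shifts with weights $p$ and $q$ are conjugate if and only if
$H (p) = H (q)$. The first embeds equivariantly in the second if and only if
$H (p) \leq H (q)$. The same holds for a larger class of shifts, which is
closed under countable tensor products and includes the shift on
$\bigotimes_G R$. (See Theorem~\ref{T:Main}.)
\item\label{I2}
When the conjugacies or embeddings in~(\ref{I1}) exist, they form a dense
$G_{\delta}$-set in a compact metrizable space of joinings.
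(See Theorem~\ref{T:Generic}.)
\item\label{I3}
Every Bernoulli shift is a tensor square, and for $G = \Z$ it has roots of
all orders. The $n$-shift is conjugate to its restriction to the gauge
invariant subfactor. (See Corollary~\ref{C:Roots}.)
\item\label{I4}
Let $P$ be an injective von Neumann algebra with separable predual and a
given faithful normal tracial state. The shift on $\bigotimes_G P$ is
classified up to conjugacy by two numbers: the entropy of the center of~$P$,
and the mean of the logarithm of the matrix size of~$P$.
(See Theorem~\ref{T:Tensor}.)
\end{enumerate}
For example, the $4$-shift is conjugate to the shift with weights
$\big( \frac12, \frac18, \frac18, \frac18, \frac18 \big)$.

Our starting point is the paper~\cite{Ph} of Phillips. In Section~2 of that
paper, towers in a commutative Bernoulli shift are used to prove a Rokhlin
property for tensor shifts with product traces. A Baire category argument
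then shows that the tracial Rokhlin property is generic on Jiang--Su stable
simple C*-algebras of tracial rank zero. Rokhlin properties lead to
classification up to cocycle conjugacy, and that problem is now well
understood, both on~$R$ (\cite{Cn1}, \cite{Oc}) and on stably finite
classifiable C*-algebras~\cite{Ga}. But all the Bernoulli shifts above are
cocycle conjugate to each other. Telling them apart is a problem about
conjugacy. For nuclear C*-algebras, result~(\ref{I4}) solves this problem for
the weak closures of the tensor shifts studied in~\cite{Ph}.

Connes and St{\o}rmer~\cite{CS} introduced their entropy in order to show
that the $n$-shifts are pairwise nonconjugate. They proved that, for
$G = \Z$, the shift with weights $p$ has entropy $H (p)$. For measure spaces,
entropy is a complete invariant of Bernoulli shifts, by the theorems of
Ornstein~\cite{Or} and Ornstein and Weiss~\cite{OW2}. To our knowledge, the
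corresponding question for~$R$ has remained open since~\cite{CS}, even for
$G = \Z$; see \cite{St} and~\cite{NS} for accounts of the subject. The
commutative theorem does not settle it, since an isomorphism of the diagonal
subalgebras has no reason to extend. Some hypothesis on $G$ is also needed.
Popa~\cite{Po} showed that, for infinite groups with property~(T), the group
generated by the ratios $p_i / p_j$ is an invariant of the shift. For such
groups, the two shifts in the example above are not even cocycle conjugate.

We adopt the strategy of Burton and Rothstein (\cite{BR}; see
also~\cite{BKS}), who proved Ornstein's theorem by applying Baire's theorem
to a space of joinings. A joining in which the two algebras commute cannot
be the graph of an isomorphism of factors. We therefore use traces on the
free product, as Biane and Voiculescu~\cite{BV} did to define a free
Wasserstein distance. The main difficulty is to prove density, for which the
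commutative proofs use a marriage lemma. We replace it by a sequential
construction in matrix algebras. The blocks of one shift are placed in the
other one at a time, each in the relative commutant of those already placed.
A small initial reserve of unused blocks makes this relative commutant large,
and the entropy inequality keeps it large to the end. The reuse of the
reserve is analogous to ``bits back'' coding in information
theory~\cite{FH}.

Section~\ref{Sec:Shifts} defines the shifts and shows that entropy is an
invariant, and Section~\ref{Sec:Join} introduces joinings. The sequential
construction is in Section~\ref{Sec:Code}. In Section~\ref{Sec:Tower}, which
is purely commutative, we build towers whose location is independent of their
contents. Section~\ref{Sec:Main} contains the proofs of (\ref{I1}),
(\ref{I2}), and~(\ref{I3}), and Section~\ref{Sec:Tensor}
deduces~(\ref{I4}).

Homomorphisms preserve adjoints, but are unital only when we say so.
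Embeddings of von Neumann algebras are unital and normal, and conjugacies
preserve the given traces. We write $\tau$ for the given tracial state on any
algebra, $\tr$ for the normalized trace on a matrix algebra, and
$\| x \|_2 = \tau (x^* x)^{1/2}$. An inequality between traces refers to
their values on positive elements. Our F{\o}lner sets $I \subset G$ are
approximately invariant under \emph{right} translation.

\section{Bernoulli shifts and their entropy}\label{Sec:Shifts}

We work with a class of shifts somewhat larger than the one in~\cite{CS}, so
that it is closed under tensor products.

\begin{dfn}\label{D:Alph}
An \emph{alphabet} is a triple $X = (\Sigma, p, c)$. Here $\Sigma$ is a
finite set with at least two elements, $p$ is a strictly positive probability
vector on~$\Sigma$, and $c$ is a function from $\Sigma$ to a multiplicative
abelian group~$\Gamma$. We require that $p = \chi \circ c$ for some
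homomorphism $\chi \colon \Gamma \to (0, \infty)$. We set $H (X) = H (p)$.
Products of alphabets are formed coordinatewise.
\end{dfn}

\begin{ntn}\label{N:Local}
Let $E$ be a finite set. For $v \in \Sigma^E$, put
$p (v) = \prod_{g \in E} p (v_g)$ and $c (v) = \prod_{g \in E} c (v_g)$. We
call $c (v)$ the \emph{charge} of~$v$. Let $A_E (X)$ be the span of those
matrix units $e_{v, v'}$ of $M_{|\Sigma|}^{\otimes E}$ for which
$c (v) = c (v')$. This algebra has one simple summand for each charge which
occurs, so it has at most $(|E| + 1)^{|\Sigma|}$ summands. The formula
$\tau (e_{v, v'}) = \delta_{v, v'} p (v)$ defines a faithful tracial state on
it. A minimal projection in the summand of charge $s$ has trace $\chi (s)$.

For $E \subset E'$ there is a unital trace preserving inclusion
$A_E (X) \subset A_{E'} (X)$. The algebras belonging to disjoint sets commute,
and generate their tensor product with the product trace. A bijection of
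finite sets induces an isomorphism of the corresponding algebras. Also,
$A_E (X \times X') = A_E (X) \otimes A_E (X')$.
\end{ntn}

\begin{lem}\label{L:Var}
Let $F \subset E$ be finite sets with $|E| \geq m |F|$, and let $Z$ be the
center valued trace of $A_E (X)$. Then
$\| Z (x) - \tau (x) \|_2 \leq m^{-1/2} \| x \|$ for all $x \in A_F (X)$.
\end{lem}

\begin{proof}
Permutations of $E$ preserve charge, so they are implemented by unitaries in
$A_E (X)$. Therefore $x$ has unitary conjugates $x_1, \ldots, x_m$ supported
on disjoint subsets of~$E$. The elements $x_j - \tau (x)$ are orthogonal for
the inner product given by~$\tau$, so their average has $2$-norm at most
$m^{-1/2} \| x \|$. The image of this average under~$Z$ is $Z (x) - \tau (x)$.
\end{proof}

\begin{dfn}\label{D:Shift}
Let $X_1, X_2, \ldots$ be a nonempty finite or infinite sequence of
alphabets. Let $X^n$ be the product of the first $n$ terms (of all of them,
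if there are fewer than~$n$). The \emph{local algebras} are
$A_E^n = A_E (X^n)$, for $E \subset G$ finite and $n \geq 1$, and their
elements are called \emph{local}. Let $\cA$ be their direct limit, and let
$M = \pi_{\tau} (\cA)''$. Left translation gives an action $\alpha$ of $G$ on
$\cA$ and on~$M$, with $\alpha_g (A_E^n) = A_{g E}^n$. We call $\alpha$ a
\emph{Bernoulli shift}. Its \emph{entropy} is
$h (\alpha) = \sum_j H (X_j) \in (0, \infty]$.
\end{dfn}

The algebra $M$ is a factor. Indeed, if $z$ is central in~$M$, then its
conditional expectation onto $A_E^n$ is central in $A_E^n$. Letting $E$
increase and using Lemma~\ref{L:Var}, we get
$\tau (z x) = \tau (z) \tau (x)$ for all local~$x$. Thus $M \cong R$.

For a single alphabet with $\Gamma = (0, \infty)$ and $c = p$, the algebra
$A_E (X)$ is the centralizer of the product state, and $\alpha$ is the
Connes--St{\o}rmer shift with weights~$p$. Infinitely many copies of the
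alphabet of the $2$-shift give the shift on $\bigotimes_G R$. Every number in
$(0, \infty]$ is the entropy of some Bernoulli shift.

\begin{ntn}\label{N:Two}
Through Section~\ref{Sec:Main}, $\alpha$ is a Bernoulli shift as in
Definition~\ref{D:Shift}, and $\beta$ is a second one. The objects for
$\beta$ which correspond to $X_j$, $X^n$, $A_E^n$, $\cA$, and $M$ are denoted
by $Y_j$, $Y^n$, $B_E^n$, $\cB$, and~$N$.
\end{ntn}

We will often use the following standard facts.

\begin{lem}\label{L:Ext}
Let $P$ be a finite dimensional C*-algebra, and let $P_1$ be a
${\mathrm{II}}_1$~factor. Every tracial state on $P$ is induced by a unital
homomorphism $P \to P_1$, which is unique up to unitary equivalence. If $P$
is a unital subalgebra of~$R$, then every unital trace preserving
homomorphism $P \to P_1$ extends to an embedding of~$R$.
\end{lem}

\begin{proof}
The first statement follows from comparison of projections. For the second,
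choose any embedding $R \to P_1$ and conjugate it by a suitable unitary.
\end{proof}

The easy half of the classification is essentially in~\cite{CS}. We prove it
for fields of embeddings, since this form is needed in
Section~\ref{Sec:Tensor}.

\begin{prp}\label{P:Mono}
Let $G$ act on a standard probability space $(\Omega, \mu)$, preserving the
measure. Suppose that $(\Theta_{\omega})_{\omega \in \Omega}$ is a measurable
field of embeddings $M \to N$ such that
$\Theta_{g \omega} \circ \alpha_g = \beta_g \circ \Theta_{\omega}$ for all
$g \in G$ and almost all~$\omega$. Then $h (\alpha) \leq h (\beta)$.
\end{prp}

\begin{proof}
Write $P \subset_{\delta} P'$ if every contraction in $P$ is within $\delta$,
in $2$-norm, of a contraction in~$P'$. Connes and St{\o}rmer~\cite{CS} define
a number $H (P_1, \ldots, P_k)$ for finite dimensional subalgebras
$P_1, \ldots, P_k$ of~$N$, and prove the following.
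\begin{enumerate}
\item
$H (P)$ is the entropy of the traces of any family of minimal projections
of~$P$ with sum~$1$.
\item
If all the $P_j$ are contained in~$P$, then $H (P_1, \ldots, P_k) \leq H (P)$.
Equality holds if $P$ is abelian and is generated by the~$P_j$.
\item
For all $d$ and $\ep > 0$ there is $\delta > 0$, independent of~$k$, such
that if $\dim (P_j) \leq d$ and $P_j \subset_{\delta} P_j'$ for all~$j$, then
$H (P_1, \ldots, P_k) \leq H (P_1', \ldots, P_k') + k \ep$.
\end{enumerate}

Fix $n$ and $\ep > 0$. Let $P$ be the diagonal subalgebra of
$A_{\{ 1 \}}^n$, and choose $\delta$ for $d = \dim (P)$ and~$\ep$. There are a
local algebra $B_E^m$ and a set $\Omega_0$ of measure greater than $1 - \ep$
such that $\Theta_{\omega} (P) \subset_{\delta} B_E^m$ for
$\omega \in \Omega_0$. Given a finite set $I \subset G$, choose $\omega$ such
that the equivariance relations hold along its orbit and
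$g^{-1} \omega \in \Omega_0$ for at least $(1 - \ep) |I|$ elements $g \in I$.
For these~$g$,
\[
\Theta_{\omega} (\alpha_g (P)) = \beta_g (\Theta_{g^{-1} \omega} (P))
  \subset_{\delta} B_{g E}^m \subset B_{I E}^m.
\]
The algebras on the left are abelian, commuting, and independent. Therefore
\[
(1 - \ep) |I| \, H (X^n) \leq |I E| \, H (Y^m) + \ep |I|.
\]
Letting $I$ run through a F{\o}lner sequence gives
$(1 - \ep) H (X^n) \leq h (\beta) + \ep$. Now let $\ep \to 0$ and
$n \to \infty$.
\end{proof}

\section{Joinings}\label{Sec:Join}

We now set up the space to which Baire's theorem will be applied.

\begin{dfn}\label{D:Join}
Let $\cA * \cB$ be the unital full free product, with the action
$\gamma = \alpha * \beta$. For unital trace preserving homomorphisms
$\theta \colon \cA \to R$ and $\theta' \colon \cB \to R$, put
$\lambda_{\theta, \theta'} = \tau \circ (\theta * \theta')$. Let $T$ be the
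weak* closure of the set of these tracial states. A \emph{joining} is a
$\gamma$-invariant element of~$T$, and $J$ is the set of all joinings. The
\emph{graph} of an equivariant embedding $\Theta \colon M \to N$ is the
joining $\lambda_{\Theta, \id}$.
\end{dfn}

The set $T$ is compact, metrizable, and $\gamma$-invariant. It is convex,
because the nonzero corners of $R$ are isomorphic to~$R$. The set $J$ is
closed in~$T$. It is nonempty, as one sees by using the two tensor factors of
$M \otimes N \cong R$. Every element of $T$ restricts to the given traces on
$\cA$ and~$\cB$. Note that the definition is symmetric in $\alpha$
and~$\beta$.

\begin{ntn}\label{N:Words}
A \emph{word} of length $m$ is a tuple $w = (x_1, y_1, \ldots, x_m, y_m)$ of
local contractions, its \emph{letters}, with $x_j \in \cA$ and $y_j \in \cB$.
Put $\lambda (w) = \lambda (x_1 y_1 \cdots x_m y_m)$. The functions
$\lambda \mapsto \lambda (w)$ determine the topology of~$T$. If $\sigma$ and
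$\rho$ are contractive maps into a tracial algebra, defined on the letters,
put
\[
w (\sigma, \rho) = \sigma (x_1) \rho (y_1) \cdots \sigma (x_m) \rho (y_m).
\]
For a second such map $\sigma'$, we have
\begin{equation}\label{E:Lip}
\big| \tau (w (\sigma, \rho)) - \tau (w (\sigma', \rho)) \big|
  \leq \sum_{j = 1}^m \| \sigma (x_j) - \sigma' (x_j) \|_2.
\end{equation}
For a local contraction $x \in \cA$ and $r > 0$, define an open subset of $J$
by
\[
U (x, r) = \big\{ \lambda \in J \colon
  \lambda \big( (x - y)^* (x - y) \big) < r^2
  \mbox{ for some } y \in \cB \big\}.
\]
\end{ntn}

\begin{lem}\label{L:Gdelta}
The set of graphs of equivariant embeddings $M \to N$ is the intersection of
countably many of the sets $U (x, r)$. A joining is the graph of a conjugacy
if and only if it is the graph both of an equivariant embedding $M \to N$
and, with the roles exchanged, of an equivariant embedding $N \to M$.
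\end{lem}

\begin{proof}
Let $\lambda \in J$, with Gelfand-Naimark-Segal representation~$\pi$. Then
$\pi (\cA)''$ and $\pi (\cB)''$ are canonically isomorphic to $M$ and~$N$.
The action $\gamma$ extends to $\pi (\cA * \cB)''$, and restricts to $\alpha$
and $\beta$ on these subalgebras. So $\lambda$ is the graph of an embedding
exactly when $\pi (\cA)'' \subset \pi (\cB)''$, and is the graph of a
conjugacy exactly when $\pi (\cA)'' = \pi (\cB)''$. The inclusion holds if and
only if $\lambda \in U (x, 1/k)$ for all $k$ and all $x$ in a countable norm
dense set of local contractions.
\end{proof}

\begin{dfn}\label{D:Std}
Let $A = \bigoplus_a M_{d (a)}$ be a local algebra, and let $\chi (a)$ be the
trace of a minimal projection in the summand~$a$. A homomorphism
$\sigma \colon A \to M_n$ is \emph{standard} if, for each~$a$, it sends such a
projection to one of rank $\lfloor n \chi (a) \rfloor$.
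\end{dfn}

Standard homomorphisms exist for every $n \geq 1$. With
$C_A = \sum_a d (a)$, they satisfy
\begin{equation}\label{E:Std}
\tr \circ \sigma \leq \tau
\qquad \mbox{and} \qquad
1 - \tr (\sigma (1)) \leq \min (1, C_A / n).
\end{equation}
The next lemma lets us prescribe the position of $\sigma$ approximately while
keeping this very precise control of its trace.

\begin{lem}\label{L:Place}
Let $\lambda \in T$, let $A \subset \cA$ and $B \subset \cB$ be local
algebras, let $\cW$ be a finite set of words with letters in $A$ and~$B$, and
let $\eta > 0$. Then there are $n_0 \geq 1$ and $\delta_0 > 0$ with the
following property. If $n \geq n_0$ and $\rho \colon B \to M_n$ is a unital
homomorphism with $\| \tr \circ \rho - \tau \| < \delta_0$, then there is a
standard homomorphism $\sigma \colon A \to M_n$ such that
$| \tr (w (\sigma, \rho)) - \lambda (w) | < \eta$ for all $w \in \cW$.
\end{lem}

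\begin{proof}
Suppose not. Then there are $n_k \to \infty$ and unital homomorphisms
$\rho_k \colon B \to M_{n_k}$, with $\tr \circ \rho_k \to \tau$, for which no
such $\sigma$ exists. Choose $\theta$ and $\theta'$ as in
Definition~\ref{D:Join} with
$| \lambda_{\theta, \theta'} (w) - \lambda (w) | < \eta$ for $w \in \cW$.
Choose standard homomorphisms $\sigma_k \colon A \to M_{n_k}$. Let $P_1$ be
the tracial ultraproduct of the algebras $M_{n_k}$ along a free ultrafilter.
It is a ${\mathrm{II}}_1$~factor, and the sequences $(\sigma_k)$ and
$(\rho_k)$ define unital trace preserving homomorphisms
$\sigma \colon A \to P_1$ and $\rho \colon B \to P_1$. By Lemma~\ref{L:Ext},
we can embed $R$ in $P_1$ so that $\theta' |_B = \rho$, and then find a
unitary $u \in P_1$ with $\theta |_A = u \sigma (\cdot) u^*$. Lift $u$ to
unitaries $u_k \in M_{n_k}$. For some~$k$, the standard homomorphism
$u_k \sigma_k (\cdot) u_k^*$ has the required property, which is a
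contradiction.
\end{proof}

\section{Sequential coding}\label{Sec:Code}

The following proposition is the heart of the argument, and is the step at
which the inequality between the entropies is used. Given $K$ blocks of the
second shift, we place among them almost $K$ blocks of the first. The $i$th
block of the first shift will be in a prescribed position relative to the
$i$th block of the second.

\begin{prp}\label{P:Code}
Let $X = X^k$ and $Y = Y^l$ for some $k$ and~$l$, and let $\delta \in (0, 1)$
satisfy $(1 - \delta) H (X) < H (Y)$. Let $F \subset G$ be finite and
nonempty, and put $A = A_F (X)$ and $B = A_F (Y)$. Let $\lambda \in T$, let
$\cW$ be a finite set of words with letters in $A$ and~$B$, and let
$\eta > 0$. For all sufficiently large~$K$, with $L = \lceil \delta K \rceil$,
there is a homomorphism
\[
\psi \colon \bigotimes_{i = L + 1}^{K} A \longrightarrow
   A_{F \times \{ 1, \ldots, K \}} (Y)
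\]
such that:
\begin{enumerate}
\item\label{Code1}
$\tau \circ \psi \leq \tau$ and $\tau (\psi (1)) > 1 - \eta$.
\item\label{Code2}
$| \tau (w (\psi_i, \rho_i)) - \lambda (w) | < \eta$ for $w \in \cW$ and
$L < i \leq K$. Here $\psi_i$ is the restriction of $\psi$ to the tensor
factor with index~$i$, and $\rho_i$ is the canonical isomorphism from $B$ to
$A_{F \times \{ i \}} (Y)$.
\end{enumerate}
\end{prp}

\begin{proof}
Choose $n_0$ and $\delta_0$ as in Lemma~\ref{L:Place}, with $\eta / 2$ in
place of~$\eta$. Put $B_i = A_{F \times \{ 1, \ldots, i \}} (Y)$. For a simple
summand $s$ of~$B_i$, let $z_s$ be its identity, let $D (s)$ be its matrix
size, and let $\tr_s$ be the corresponding extreme tracial state of~$B_i$.

\emph{Step 1: the construction.}
For $i = L, \ldots, K$, we construct homomorphisms
$\psi^{(i)} \colon A^{\otimes (i - L)} \to B_i$ such that
\begin{equation}\label{E:Dom}
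\tr_s \circ \psi^{(i)} \leq \tau
\quad \mbox{for every summand $s$ of $B_i$}.
\end{equation}
Let $\psi^{(L)} \colon \C \to B_L$ be the unital map. Suppose that
$L < i \leq K$ and that $\phi = \psi^{(i - 1)}$ has been constructed. Write
$A' = A^{\otimes (i - 1 - L)}$ for its domain.

Let $s$ be a summand of $B_i$ and let $y \in B$ be positive. Since
$\rho_i (y)$ commutes with $B_{i - 1}$, the functional
$b \mapsto \tr_s (b \rho_i (y))$ is a positive trace on $B_{i - 1}$ of total
mass $\tr_s (\rho_i (y))$. It is thus a nonnegative combination of extreme
tracial states, and (\ref{E:Dom}) for $i - 1$ gives
\begin{equation}\label{E:Dom2}
\tr_s (\phi (x) \rho_i (y)) \leq \tau (x) \, \tr_s (\rho_i (y))
\quad \mbox{for all positive $x \in A'$}.
\end{equation}

For a simple summand $u$ of~$A'$, let $e_u$ be its identity, $d (u)$ its
matrix size, and $\chi (u)$ the trace of one of its minimal projections. Put
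\[
q_{u, s} = \phi (e_u) z_s, \qquad
\mu (u, s) = \tau (q_{u, s}), \qquad
\nu (u, s) = \tau (e_u) \tau (z_s).
\]
The projections $q_{u, s}$ are orthogonal, have sum $\phi (1)$, and commute
with $\rho_i (B)$. The numbers $\nu (u, s)$ form a probability distribution,
and $\mu \leq \nu$ by~(\ref{E:Dom2}).

Suppose $q_{u, s} \neq 0$. The relative commutant $P_{u, s}$ of
$\phi (A') q_{u, s}$ in $q_{u, s} B_i q_{u, s}$ is a full matrix algebra.
Computing the rank of $q_{u, s}$ shows that its size is
\begin{equation}\label{E:Size}
n (u, s) = \frac{\mu (u, s)}{\nu (u, s)} \, n^* (u, s),
\qquad \mbox{where} \quad n^* (u, s) = D (s) \chi (u).
\end{equation}
The formula $\rho_{u, s} (y) = q_{u, s} \rho_i (y)$ defines a unital
homomorphism $B \to P_{u, s}$. Call $(u, s)$ \emph{good} if
$n (u, s) \geq n_0$ and $\| \tr \circ \rho_{u, s} - \tau \| < \delta_0$.
Choose a standard homomorphism $\sigma_{u, s} \colon A \to P_{u, s}$, taking
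the one provided by Lemma~\ref{L:Place} if $(u, s)$ is good. Define
\[
\sigma_i = \sum_{u, s} \sigma_{u, s}
\qquad \mbox{and} \qquad
\psi^{(i)} (x \otimes x') = \phi (x) \sigma_i (x').
\]
Here and below, terms involving $P_{u, s}$ are omitted when $q_{u, s} = 0$.
Since $\phi$ and $\sigma_i$ have commuting ranges, $\psi^{(i)}$ is a
homomorphism. For positive $x \in A'$ and $x' \in A$, (\ref{E:Std})
and~(\ref{E:Dom2}) give
\[
\tr_s \big( \psi^{(i)} (x \otimes x') \big)
 = \sum_u \tr_s (\phi (x e_u)) \, \tr (\sigma_{u, s} (x'))
 \leq \tau (x) \tau (x').
\]
Each summand of $A' \otimes A$ has a minimal projection which is an
elementary tensor, so (\ref{E:Dom}) holds for~$i$. Finally, set
$\psi = \psi^{(K)}$.

\emph{Step 2: the numbers $n^* (u, s)$ are usually exponentially large.}
Put
\[
\ep_K = \max_{L < i \leq K} \, \sum_{u, s} \nu (u, s)
          \min \big( 1, \, n^* (u, s)^{-1} \big).
\]
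We claim that $K \ep_K \to 0$ as $K \to \infty$.

Let $p$ and $p'$ be the probability vectors of $X$ and~$Y$. The distribution
$\nu$ can be described as follows. Choose independent random configurations
$v$, on $(i - 1 - L) |F|$ sites, and $v'$, on $i |F|$ sites, using the product
measures given by $p$ and~$p'$. Let $u$ be the list of charges of the blocks
of~$v$, and let $s$ be the charge of~$v'$. Then $\chi (u) = p (v)$ and
$\tau (z_s) = D (s) p' (v')$, so
\begin{equation}\label{E:Log}
\log n^* (u, s) = \log \tau (z_s) + \big[ \log p (v) - \log p' (v') \big].
\end{equation}
The expression in brackets is a sum of at most $2 K |F|$ independent,
uniformly bounded random variables. Its mean is at least
$|F| \big( i H (Y) - (i - L) H (X) \big)$. This is an affine function of~$i$.
Evaluating at $i = L$ and $i = K$ shows that it is at least $\kappa K$, where
\[
\kappa = |F| \min \big( \delta H (Y), \, H (Y) - (1 - \delta) H (X) \big) > 0.
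\]
By Hoeffding's inequality, the bracket is less than $3 \kappa K / 4$ with
probability at most $e^{- \kappa' K}$, for some $\kappa' > 0$ independent of
$i$ and~$K$. The number of summands of $B_i$ is bounded by a polynomial
in~$K$. So the probability that $\tau (z_s) < e^{- \kappa K / 4}$ is at most
this polynomial times $e^{- \kappa K / 4}$. Outside these two events,
(\ref{E:Log}) gives $n^* (u, s) \geq e^{\kappa K / 2}$. The claim follows.

\emph{Step 3: proof of~(\ref{Code1}).}
We have $\mu \leq \nu$ and, by~(\ref{E:Size}), $\mu / n = \nu / n^*$. Hence,
for every $C \geq 1$ and at every stage~$i$,
\begin{equation}\label{E:Small}
\sum_{u, s} \mu (u, s) \min \big( 1, \, C / n (u, s) \big) \leq C \ep_K.
\end{equation}
Put $\Delta_i = 1 - \tau (\psi^{(i)} (1))$, so that $\Delta_L = 0$. By
(\ref{E:Std}) and~(\ref{E:Small}),
\[
0 \leq \Delta_i - \Delta_{i - 1}
 = \sum_{u, s} \mu (u, s) \big( 1 - \tr (\sigma_{u, s} (1)) \big)
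 \leq C_A \ep_K.
\]
Thus $\Delta_K \leq C_A K \ep_K \to 0$. Together with (\ref{E:Dom}), this
proves~(\ref{Code1}).

\emph{Step 4: proof of~(\ref{Code2}).}
Fix~$i$, and use the notation of Step~1. Let $y$ be a minimal central
projection of~$B$. By~(\ref{E:Dom2}),
\[
\mu (u, s) \, \tr (\rho_{u, s} (y)) \leq \nu (u, s) \, \tr_s (\rho_i (y)).
\]
The sum over $(u, s)$ of the differences between the two sides is
$\tau \big( (1 - \phi (1)) \rho_i (y) \big)$, which is at most~$\Delta_K$.
Also, $\sum_{u, s} (\nu (u, s) - \mu (u, s)) \leq \Delta_K$, and
Lemma~\ref{L:Var} gives
\[
\sum_{u, s} \nu (u, s) \, | \tr_s (\rho_i (y)) - \tau (y) | \leq L^{-1/2}.
\]
Combining these three estimates, we get
\[
\sum_{u, s} \mu (u, s) \, | \tr (\rho_{u, s} (y)) - \tau (y) |
  \leq 2 \Delta_K + L^{-1/2}.
\]
The norm $\| \tr \circ \rho_{u, s} - \tau \|$ is the sum of the absolute
values here over the minimal central projections $y$ of~$B$. By
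(\ref{E:Small}), the pairs with $n (u, s) < n_0$ have total $\mu$-measure at
most $n_0 \ep_K$. So the good pairs have total $\mu$-measure at least
\[
1 - \Delta_K - n_0 \ep_K
  - \delta_0^{-1} \dim (B) \big( 2 \Delta_K + L^{-1/2} \big),
\]
which tends to~$1$ as $K \to \infty$. For $w \in \cW$ we have
\[
\tau (w (\sigma_i, \rho_i))
  = \sum_{u, s} \mu (u, s) \, \tr (w (\sigma_{u, s}, \rho_{u, s})).
\]
Therefore $| \tau (w (\sigma_i, \rho_i)) - \lambda (w) | < 3 \eta / 4$ for all
large~$K$, uniformly in~$i$.

The maps $\sigma_j$ have commuting ranges, and the projections
$\sigma_j (1) = \psi^{(j)} (1)$ decrease with~$j$. So
$\psi_i (x) = \sigma_i (x) \psi (1)$, whence
$\| \psi_i (x) - \sigma_i (x) \|_2 \leq \Delta_K^{1/2} \| x \|$. Now
(\ref{Code2}) follows from~(\ref{E:Lip}).
\end{proof}

\section{Towers which are independent of their contents}\label{Sec:Tower}

To apply Proposition~\ref{P:Code} equivariantly, we must divide most of $G$
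into blocks, in a way determined by the second shift. The division has to
commute exactly with all operators inside the blocks. Markers with a similar
insensitivity are used in~\cite{KS} and, for general groups, in~\cite{Se}.
The random choice of colors in the next proof follows~\cite{AW}.

In this section, $(\Sigma, p)$ comes from an alphabet, $\Omega = \Sigma^G$
has the product measure~$\mu$, and $(g \omega) (h) = \omega (g^{-1} h)$. The
group acts on the space $2^G$ of its subsets by left translation.

\begin{lem}\label{L:Stop}
For every $\ep > 0$ there are equivariant Borel maps
$\xi, S \colon \Omega \to 2^G$ such that:
\begin{enumerate}
\item\label{Stop1}
For almost every~$\omega$, the set $\xi (\omega)$ has trivial stabilizer.
\item\label{Stop2}
$\mu (\{ \omega \colon 1 \in S (\omega) \}) < \ep$.
\item\label{Stop3}
If $\omega'$ agrees with $\omega$ on $S (\omega)$, then
$\xi (\omega') = \xi (\omega)$ and $S (\omega') = S (\omega)$.
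\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\ep < 1$. Fix $a \in \Sigma$, and put $r = p (a) < 1$ and
$\delta = \ep / 2$. Choose a prime $m \geq 3$ such that
\[
m (1 - \delta + \delta r)^m + m^3 r^m < \delta.
\]
Choose $W \subset G$ with $m$ elements and trivial stabilizer. (The stabilizer
of any $m$-element set acts freely on it, so is trivial unless the set is a
coset of a subgroup of order~$m$. In that case, replace one point by a point
outside the set.) Define
\[
\xi (\omega) = \{ g \in G \colon \omega = a \mbox{ on } g W \}.
\]
Let $h \neq 1$. For every $g$ we have $h g W \neq g W$. So, with probability
at least $r^m (1 - r)$, we have $g \in \xi (\omega)$ and
$h g \notin \xi (\omega)$. Infinitely many of these events depend on disjoint
sets of coordinates, so almost surely one of them occurs. This
proves~(\ref{Stop1}).

Let $\Xi \subset 2^G$ be the set of points with trivial stabilizer. A Borel
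graph of bounded degree has a finite Borel coloring~\cite{KST}. So there is a
Borel function $\mathrm{col}$ from $\Xi$ to a finite set such that, for every
$\xi \in \Xi$, the colors $\mathrm{col} (g^{-1} \xi)$ for $g \in W$ are
distinct. Given a set $C$ of colors, define
\[
D (\omega) = \{ g \in G \colon \mathrm{col} (g^{-1} \xi (\omega)) \in C \}
\]
if $\xi (\omega) \in \Xi$, and $D (\omega) = \varnothing$ otherwise. If each
color is put in $C$ independently with probability~$\delta$, then the expected
value of
\begin{equation}\label{E:Color}
\mu (\{ \omega \colon 1 \in D (\omega) \})
  + m \int_{\Omega} r^{| D (\omega) \cap W |} \, d \mu (\omega)
\end{equation}
is $\delta + m (1 - \delta + \delta r)^m$. Fix $C$ for which (\ref{E:Color})
is at most this number, and define
\[
S (\omega) = D (\omega) \cup
  \bigcup \big\{ g W \colon
     \omega = a \mbox{ on } D (\omega) \cap g W \big\}.
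\]

We prove~(\ref{Stop3}). Suppose that $\omega' = \omega$ on $S (\omega)$, and
let $g \in G$. If $\omega = a$ on $D (\omega) \cap g W$, then $\omega$ and
$\omega'$ agree on all of $g W$. If not, both differ from $a$ at some point of
$g W$. So $\xi (\omega') = \xi (\omega)$, and hence
$D (\omega') = D (\omega)$. Since $\omega$ and $\omega'$ agree on this last
set, $S (\omega') = S (\omega)$.

We prove~(\ref{Stop2}). Let $\Omega_0$ be the set of $\omega$ such that no set
$g W$ with $g \in \xi (\omega)$ meets~$W$. Its complement has measure at most
$m^2 r^m$. Fix $V \subset W$. Suppose that $\omega \in \Omega_0$, that
$D (\omega) \cap W = V$, and that $\omega = a$ on~$V$. Changing $\omega$
arbitrarily on $V$ neither adds points to $\xi (\omega)$ nor removes any, so
it preserves the condition $D (\omega) \cap W = V$. Conditioning on the
coordinates outside~$V$, we see that the set of such $\omega$ has measure at
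most $r^{|V|} \mu (\{ \omega \colon D (\omega) \cap W = V \})$. Summing
over~$V$ gives
\[
\mu (\{ \omega \colon \omega = a \mbox{ on } D (\omega) \cap W \})
 \leq m^2 r^m + \int_{\Omega} r^{| D (\omega) \cap W |} \, d \mu (\omega).
\]
Exactly $m$ translates $g W$ contain~$1$. By equivariance, the measure
in~(\ref{Stop2}) is thus at most the sum of (\ref{E:Color}) and $m^3 r^m$,
which is less than~$\ep$.
\end{proof}

\begin{dfn}\label{D:String}
A \emph{string} of length $K$ and shape $F$ is a tuple
$t = (F; g_1, \ldots, g_K)$, where $F \subset G$ is finite and nonempty and
the sets $g_1 F, \ldots, g_K F$ are disjoint. These sets are its
\emph{blocks}, and their union is its \emph{support} $|t|$. For $g \in G$,
put $g t = (F; g g_1, \ldots, g g_K)$.
\end{dfn}

\begin{prp}\label{P:Tower}
Let $Q \subset G$ be a finite set containing~$1$, and let $\ep > 0$. There is
a finite set $\cF$ of shapes with the following property. For every
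$K \geq 1$, one can assign to each $\omega \in \Omega$, in a Borel way, a set
$\Lambda (\omega)$ of strings of length~$K$ with shapes in~$\cF$, so that:
\begin{enumerate}
\item\label{Tow1}
The strings in $\Lambda (\omega)$ have disjoint supports, and
$\Lambda (g \omega) = g \Lambda (\omega)$ for $g \in G$.
\item\label{Tow2}
If $\omega'$ agrees with $\omega$ outside the supports of the strings in
$\Lambda (\omega)$, then $\Lambda (\omega') = \Lambda (\omega)$.
\item\label{Tow3}
For $0 \leq L \leq K$, the probability that $Q \subset g_i F$ for some
$(F; g_1, \ldots, g_K) \in \Lambda (\omega)$ and some $i > L$ is at least
$(1 - \ep) (1 - L / K)$.
\end{enumerate}
\end{prp}

\begin{proof}
Apply Lemma~\ref{L:Stop} with $\ep / (3 |Q|)$ in place of~$\ep$. Let
$(Z, \nu)$ be the factor of $\Omega$ given by
$\omega \mapsto z = (\xi (\omega), S (\omega))$. The action on $Z$ is
essentially free. We will define $\Lambda (\omega)$ as a function of~$z$,
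using only strings whose supports miss $S (\omega)$. Then (\ref{Tow2}) will
follow from Lemma \ref{L:Stop}(\ref{Stop3}). On the invariant null sets which
are discarded along the way, we take $\Lambda = \varnothing$. Fix a Borel
linear order on~$Z$.

The orbit relation on $Z$ is hyperfinite off a null set (\cite{OW1},
\cite{CFW}). So it has a Borel equivalence subrelation $\sim$ with finite
classes such that, with probability greater than $1 - \ep / 3$, we have
$g^{-1} z \sim z$ for all $g \in Q$. For given~$z$, partition $G$ into finite
sets by putting $g$ and $h$ together when $g^{-1} z \sim h^{-1} z$. Remove
$S (\omega)$ from each of these sets, and call the nonempty sets which remain
the blocks of~$z$. Write each block as $g F$, where $g$ is the element of the
block for which $g^{-1} z$ is least, and call $F$ its shape. All of this is
equivariant. So there are Borel sets $Z_F \subset Z$ such that the blocks of
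$z$ of shape $F$ are exactly the sets $g F$ with $g^{-1} z \in Z_F$.

With probability greater than $1 - 2 \ep / 3$, the set $Q$ is contained in a
block. Choose a finite set $\cF$ of shapes such that, with probability greater
than $1 - \ep$, it is contained in a block with shape in~$\cF$. This
probability is
\begin{equation}\label{E:Cover}
\sum_{F \in \cF} \big| \{ g \in G \colon Q \subset g F \} \big| \cdot \nu (Z_F).
\end{equation}

Now let $K$ be given, and let $F \in \cF$. By Poincar\'e recurrence, almost
every orbit which meets $Z_F$ meets it in an infinite set. So, off an
invariant null set, the restriction of the orbit relation to $Z_F$ has a Borel
equivalence subrelation all of whose classes have exactly $K$ elements
(\cite{KM}, Section~7). For each such class
$\{ g_1^{-1} z < \cdots < g_K^{-1} z \}$ in the orbit of~$z$, put
$(F; g_1, \ldots, g_K)$ in $\Lambda (\omega)$. Then (\ref{Tow1}) holds. The
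set of points of $Z_F$ which come $i$th in their class has measure
$\nu (Z_F) / K$. So the probability in~(\ref{Tow3}) is $1 - L / K$
times~(\ref{E:Cover}).
\end{proof}

\section{Conjugacies are generic}\label{Sec:Main}

We combine the last two sections to show that the open sets of
Notation~\ref{N:Words} are dense.

\begin{prp}\label{P:Dense}
Suppose $h (\alpha) \leq h (\beta)$. Then $U (x_0, r)$ is dense in $J$ for
every local contraction $x_0 \in \cA$ and every $r > 0$.
\end{prp}

\begin{proof}
Let $\lambda \in J$, let $\cW$ be a finite set of words of length at most~$m$,
and let $\ep \in \big( 0, \frac13 \big)$. It is enough to find
$\lambda' \in J$ and $y_0 \in \cB$ such that
\begin{equation}\label{E:Goal1}
| \lambda' (w) - \lambda (w) | \leq 2 m \sqrt{\ep} + 4 \ep
\quad \mbox{for $w \in \cW$}
\end{equation}
and
\begin{equation}\label{E:Goal2}
\lambda' \big( (x_0 - y_0)^* (x_0 - y_0) \big)^{1/2} \leq 2 \sqrt{\ep} + \ep.
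\end{equation}

\emph{Step 1: the choices.}
Choose a finite set $Q \subset G$ containing~$1$, and integers $k$ and~$l$,
such that $x_0$ and all letters of the words in $\cW$ lie in $A_Q^k$ or
$B_Q^l$, as appropriate. Since $H (X^k)$ is finite and at most $h (\beta)$, we
can increase $l$ so that $(1 - \ep) H (X^k) < H (Y^l)$. From now on we drop
the superscripts $k$ and~$l$ on the local algebras.

Let $(\Omega, \mu)$ be as in Section~\ref{Sec:Tower}, for the alphabet~$Y_1$.
The diagonal matrix units of $Y_1$ generate an equivariant copy of
$L^{\infty} (\Omega, \mu)$ in~$N$. Apply Proposition~\ref{P:Tower} to $Q$
and~$\ep$, obtaining~$\cF$. For $F \in \cF$, let $\cW_F$ be the finite set of
all translates $\gamma_g (w)$ with $w \in \cW$ and $g Q \subset F$. Choose $K$
so large that $L = \lceil \ep K \rceil \leq 2 \ep K$ and so that, for every
$F \in \cF$, Proposition~\ref{P:Code} applies to $\lambda$ and $\cW_F$ with
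$\delta = \eta = \ep$. Call the resulting homomorphisms~$\psi^F$. Let
$\Lambda$ be as in Proposition~\ref{P:Tower} for this~$K$.

Let $t = (F; g_1, \ldots, g_K)$ be a string with $F \in \cF$. Let $A_t$ be the
algebra generated by the $A_{g_i F}$ with $i > L$; it is their tensor product.
Using the bijection $(h, i) \mapsto g_i h$ from
$F \times \{ 1, \ldots, K \}$ to~$|t|$, transport $\psi^F$ to a homomorphism
$\psi_t \colon A_t \to B_{|t|}$. Then
$\psi_{g t} \circ \alpha_g = \beta_g \circ \psi_t$ for $g \in G$. Say that $t$
\emph{covers} a set if that set is contained in $g_i F$ for some $i > L$.
Since $\lambda$ is invariant,
\begin{equation}\label{E:Local}
| \tau (w (\psi_t, \id)) - \lambda (w) | < \ep
\quad \mbox{whenever $w \in \cW$ and $t$ covers $Q$}.
\end{equation}

\emph{Step 2: an approximate embedding.}
Let $f_t \in N$ be the indicator function of
$\{ \omega \colon t \in \Lambda (\omega) \}$, so that
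$\beta_g (f_t) = f_{g t}$. By Proposition \ref{P:Tower}(\ref{Tow2}), $f_t$ does
not depend on the coordinates in~$|t|$. Hence it commutes with $B_{|t|}$, and
$\tau (f_t b) = \tau (f_t) \tau (b)$ for $b \in B_{|t|}$. The projections
$f_t$, for $t$ covering~$Q$, are orthogonal. By Proposition
\ref{P:Tower}(\ref{Tow3}), their sum $f$ satisfies
$\tau (f) \geq 1 - 3 \ep$. Define a homomorphism $\Psi \colon A_Q \to N$ by
\[
\Psi (x) = \sum_{t \ \mathrm{covers} \ Q} f_t \psi_t (x).
\]
If $t$ covers~$Q$, then $f_t$ commutes with $B_Q$. So for $w \in \cW$ we have
$w (\Psi, \id) = \sum_t f_t \, w (\psi_t, \id)$, and (\ref{E:Local}) gives
\begin{equation}\label{E:PsiMom}
| \tau (w (\Psi, \id)) - \lambda (w) | \leq 4 \ep.
\end{equation}

\emph{Step 3: correction to an exact embedding on a large set.}
Let $I \subset G$ be finite. We claim that there is an embedding
$\theta_I \colon M \to N$ such that
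\begin{equation}\label{E:Correct}
\| \theta_I (\alpha_g (x)) - \beta_g (\Psi (x)) \|_2 \leq 2 \sqrt{\ep}
\end{equation}
for all $g \in I$ and all contractions $x \in A_Q$.

For a finite set $C$ of strings, let $f_C$ be the indicator function of the
set of $\omega$ for which $C$ is exactly the set of strings in
$\Lambda (\omega)$ whose supports meet $I Q$. These countably many projections
have sum~$1$. Fix $C$ with $f_C \neq 0$. The strings in $C$ have disjoint
supports, and $f_C$ does not depend on the coordinates in these supports.
Therefore $b \mapsto f_C b$ is a unital trace preserving homomorphism
\begin{equation}\label{E:fC}
\bigotimes_{t \in C} B_{|t|} \longrightarrow f_C N f_C,
\end{equation}
for the normalized trace on the corner.

For each $t \in C$, embed $B_{|t|}$ in a copy $R_t$ of~$R$, unitally and
preserving the trace. The functional $\tau - \tau \circ \psi_t$ is a positive
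trace on~$A_t$ of total mass $\tau (1 - \psi_t (1))$. By Lemma~\ref{L:Ext}, we
can add to $\psi_t$ a homomorphism into the corner of $R_t$ determined by
$1 - \psi_t (1)$, so as to get a unital trace preserving homomorphism
$\widetilde{\psi}_t \colon A_t \to R_t$. It satisfies
$\widetilde{\psi}_t (x) \psi_t (1) = \psi_t (x)$. Use Lemma~\ref{L:Ext} to
extend (\ref{E:fC}) to $\bigotimes_{t \in C} R_t$, and compose with
$\bigotimes_{t \in C} \widetilde{\psi}_t$. The result is a unital trace
preserving homomorphism from the finite dimensional subalgebra
$\bigotimes_{t \in C} A_t$ of $M$ to $f_C N f_C$. Extend it to an embedding
$\theta_C \colon M \to f_C N f_C$. (If $C$ is empty, take any embedding.) Then
\begin{equation}\label{E:thetaC}
\theta_C (x) \psi_t (1) = f_C \psi_t (x)
\quad \mbox{for $t \in C$ and $x \in A_t$}.
\end{equation}
Put $\theta_I = \sum_C \theta_C$.

Let $g \in I$, and let $x \in A_Q$ be a contraction. We have
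\[
\beta_g (\Psi (x))
  = \sum_{t \ \mathrm{covers} \ g Q} f_t \psi_t (\alpha_g (x)).
\]
Suppose that some $t \in C$ covers $g Q$. This $t$ is unique, and
(\ref{E:thetaC}) gives
\[
f_C \big[ \theta_I (\alpha_g (x)) - \beta_g (\Psi (x)) \big]
  = \theta_C (\alpha_g (x)) (1 - \psi_t (1)).
\]
The square of the $2$-norm of this element is at most $\ep \tau (f_C)$. The
remaining projections $f_C$ have sum $1 - \beta_g (f)$, which has trace at
most $3 \ep$ and annihilates $\beta_g (\Psi (x))$. So the square of the left
side of (\ref{E:Correct}) is at most $\ep + 3 \ep$, and the claim is proved.

\emph{Step 4: averaging.}
Define
\[
\lambda_I = \frac{1}{|I|} \sum_{g \in I}
    \lambda_{\theta_I, \id} \circ \gamma_g \in T,
\]
and let $\lambda'$ be a weak* limit point of these states along a F{\o}lner
sequence. Then $\lambda' \in J$. Let $g \in I$ and $w \in \cW$. By
(\ref{E:Lip}) and~(\ref{E:Correct}), the number
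\[
(\lambda_{\theta_I, \id} \circ \gamma_g) (w)
  = \tau \big( w (\theta_I \circ \alpha_g, \, \beta_g) \big)
\]
is within $2 m \sqrt{\ep}$ of
$\tau ( w (\beta_g \circ \Psi, \beta_g)) = \tau (w (\Psi, \id))$. With
(\ref{E:PsiMom}), this proves~(\ref{E:Goal1}).

Choose $y_0 \in \cB$ with $\| y_0 - \Psi (x_0) \|_2 < \ep$. This choice does
not depend on~$I$. By~(\ref{E:Correct}), for all $I$ and all $g \in I$,
\[
\| \theta_I (\alpha_g (x_0)) - \beta_g (y_0) \|_2 \leq 2 \sqrt{\ep} + \ep.
\]
Squaring, averaging over~$g$, and passing to the limit
gives~(\ref{E:Goal2}).
\end{proof}

\begin{thm}\label{T:Generic}
Let $\alpha$ and $\beta$ be Bernoulli shifts of a countably infinite amenable
group. If $h (\alpha) \leq h (\beta)$, then the graphs of equivariant
embeddings $M \to N$ form a dense $G_{\delta}$-set in~$J$. If
$h (\alpha) = h (\beta)$, then the graphs of conjugacies form a dense
$G_{\delta}$-set in~$J$.
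\end{thm}

\begin{proof}
The first statement follows from Lemma~\ref{L:Gdelta},
Proposition~\ref{P:Dense}, and Baire's theorem. If the entropies are equal, it
applies in both directions, in the same space~$J$. By Lemma~\ref{L:Gdelta},
the intersection of the two dense $G_{\delta}$-sets is the set of graphs of
conjugacies.
\end{proof}

\begin{thm}\label{T:Main}
Let $\alpha$ and $\beta$ be Bernoulli shifts of a countably infinite amenable
group. Then $\alpha$ is conjugate to $\beta$ if and only if
$h (\alpha) = h (\beta)$, and $\alpha$ embeds equivariantly in $\beta$ if and
only if $h (\alpha) \leq h (\beta)$.
\end{thm}

\begin{proof}
Since $J$ is nonempty, the conditions are sufficient by
Theorem~\ref{T:Generic}. They are necessary by Proposition~\ref{P:Mono},
applied to a one point space.
\end{proof}

\begin{cor}\label{C:Roots}
Let $\beta$ be a Bernoulli shift of~$G$.
\begin{enumerate}
\item\label{Roots1}
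If $\alpha$ is a Bernoulli shift with $h (\alpha) < h (\beta)$, then $\beta$
is conjugate to $\alpha \otimes \alpha'$ for some Bernoulli shift~$\alpha'$.
Also, $\beta$ is conjugate to the tensor square of a Bernoulli shift.
\item\label{Roots2}
If $G = \Z$ and $k \geq 2$, then $\beta$ is conjugate to the $k$th power of a
Bernoulli shift.
\item\label{Roots3}
Let $\beta$ be the $n$-shift, and let $D$ be a closed group of diagonal
unitaries in~$M_n$. Then $\beta$ is conjugate to its restriction to the fixed
point algebra of the infinite tensor product action of~$D$.
\end{enumerate}
\end{cor}

\begin{proof}
Tensor products of Bernoulli shifts are Bernoulli shifts, and the entropies
add. When $G = \Z$, grouping $k$ consecutive sites shows that $\alpha^k$ is a
Bernoulli shift of entropy $k h (\alpha)$. So (\ref{Roots1})
and~(\ref{Roots2}) follow from Theorem~\ref{T:Main}. The restriction
in~(\ref{Roots3}) is the Bernoulli shift of the alphabet with uniform weights,
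$\Gamma = \widehat{D} \times \Z$, and $c (j) = (\zeta_j, 1)$, where $\zeta_j$
is the character given by the $j$th diagonal entry. Its entropy is $\log n$.
\end{proof}

\section{Tensor shifts}\label{Sec:Tensor}

Let $P$ be an injective von Neumann algebra with separable predual and a
faithful normal tracial state~$\tau$. The \emph{tensor shift} over $P$ is the
action of $G$ by translation on $\bigotimes_G (P, \tau)$. If $A$ is a
separable nuclear unital C*-algebra with a tracial state~$\tau_0$, then the
shift on $\bigotimes_G A$, in the representation given by the product trace,
extends to the tensor shift over $\pi_{\tau_0} (A)''$.

\begin{ntn}\label{N:Tensor}
Identify the center of $P$ with $L^{\infty} (\Sigma, \pi)$ for a standard
probability space $(\Sigma, \pi)$. By the type decomposition and Connes'
theorem~\cite{Cn2}, there is a measurable partition
$\Sigma = \Sigma_{\infty} \sqcup \Sigma_1 \sqcup \Sigma_2 \sqcup \cdots$ such
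that
\[
P = \big( L^{\infty} (\Sigma_{\infty}) \otimes R \big) \oplus
    \bigoplus_{k \geq 1} \big( L^{\infty} (\Sigma_k) \otimes M_k \big).
\]
Let $h_{\mathrm{c}} (P) \in [0, \infty]$ be the Shannon entropy of~$\pi$,
which is infinite unless $\pi$ is purely atomic. Put
$h_{\mathrm{q}} (P) = \sum_{k \geq 1} \pi (\Sigma_k) \log k$ if
$\pi (\Sigma_{\infty}) = 0$, and $h_{\mathrm{q}} (P) = \infty$ otherwise. Let
$(\Omega, \mu) = (\Sigma, \pi)^G$, with the shift action. If $P$ is not a
factor, this action is ergodic and essentially free.
\end{ntn}

By a \emph{field} over $\Omega$ we mean a measurable field of finite factors
$(P_{\omega})$, together with a cocycle of isomorphisms
$P_{\omega} \to P_{g \omega}$. Its direct integral carries an action of~$G$.
Let $X$ be an alphabet, and let $E \subset \Omega$ have positive measure. Put
$E_{\omega} = \{ g \in G \colon g^{-1} \omega \in E \}$, so that
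$E_{g \omega} = g E_{\omega}$. We get a field $P (X, E)$ by taking
$P (X, E)_{\omega}$ to be the weak closure of the union of the $A_F (X)$ with
$F \subset E_{\omega}$ finite, and letting $G$ act by translation. The direct
integral of $P (X, \Omega)$ is the tensor product of the shift on
$L^{\infty} (\Omega)$ and the Bernoulli shift of~$X$.

The next lemma transports an isomorphism along the orbits, a device which is
familiar from the commutative theory (see~\cite{Bw}).

\begin{lem}\label{L:Induce}
Assume that $P$ is not a factor. Let $k \geq 1$ be an integer, let
$\mu (E) = 1 / k$, and let $X$ and $Y$ be alphabets with $H (X) = k H (Y)$.
Then the fields $P (X, E)$ and $P (Y, \Omega)$ are isomorphic.
\end{lem}

\begin{proof}
We ignore null sets. The orbit relation on $\Omega$ is ergodic and
hyperfinite. So its restriction to $E$ is generated by a single
transformation, and any two sets of the same measure are related by a partial
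isomorphism within orbits. Building a tower of height $k$ over~$E$, we get a
transformation $V$ of~$\Omega$, with the same orbits as~$G$, such that
$E, V E, \ldots, V^{k - 1} E$ partition~$\Omega$.

Given~$\omega$, choose $\omega_0 \in E$ in its orbit, and define a bijection
$b \colon \Z \to G$ by $b (j)^{-1} \omega = V^j \omega_0$. It maps $k \Z$ onto
$E_{\omega}$. So it identifies $P (X, E)_{\omega}$ with the factor built from
$X$ on the sites~$k \Z$, and $P (Y, \Omega)_{\omega}$ with the factor built
from $Y$ on the sites~$\Z$. Translation by $k$ acts on these two factors as
Bernoulli shifts of~$\Z$, with entropies $H (X)$ and $k H (Y)$. Fix a
conjugacy between them, using Theorem~\ref{T:Main}, and transport it by~$b$ to
an isomorphism $P (X, E)_{\omega} \to P (Y, \Omega)_{\omega}$.

Another choice of $\omega_0$ composes $b$ with translation by a multiple
of~$k$, so gives the same isomorphism. Replacing $\omega$ by $g \omega$
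replaces $b$ by $g b$. Hence these isomorphisms are equivariant. They are
measurable, because $\omega_0$ can be chosen measurably.
\end{proof}

\begin{prp}\label{P:Split}
Assume that $P$ is not abelian. Then the tensor shift over $P$ is conjugate to
the tensor product of the shift on $L^{\infty} (\Omega, \mu)$ and a Bernoulli
shift of entropy $h_{\mathrm{q}} (P)$.
\end{prp}

\begin{proof}
If $P$ is a factor, it is $M_k$ or $R = \bigotimes_{j \geq 1} M_2$, and the
tensor shift is itself such a Bernoulli shift. So suppose $P$ is not a factor.
Let $U_k$ be the alphabet of the $k$-shift, and put
$E_k = \{ \omega \colon \omega (1) \in \Sigma_k \}$. The tensor shift is the
direct integral of the field
\[
\bigotimes_{2 \leq k < \infty} P (U_k, E_k) \otimes
\bigotimes_{j \geq 1} P (U_2, E_{\infty}),
\]
in which terms coming from null sets are omitted. Since $\mu$ has no atoms,
each remaining set $E_k$, including $E_{\infty}$, has a countable partition
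into sets whose measures are reciprocals of integers. The local algebras of
$U_k$ are full tensor powers of~$M_k$. So $P (U_k, E)$ is the tensor product
of the fields $P (U_k, E')$ as $E'$ runs through any countable partition
of~$E$. By Lemma~\ref{L:Induce}, each of the resulting fields $P (U_k, E')$ is
isomorphic to $P (Y, \Omega)$ for an alphabet $Y$ with
$H (Y) = \mu (E') \log k$. These entropies add up to $h_{\mathrm{q}} (P)$.
Taking the direct integral gives the result.
\end{proof}

\begin{thm}\label{T:Tensor}
Let $G$ be a countably infinite amenable group. Let $P$ and $P'$ be injective
von Neumann algebras with separable preduals and given faithful normal tracial
states. The tensor shifts over $P$ and $P'$ are conjugate if and only if
\[
h_{\mathrm{c}} (P) = h_{\mathrm{c}} (P')
\qquad \mbox{and} \qquad
h_{\mathrm{q}} (P) = h_{\mathrm{q}} (P').
\]
\end{thm}

\begin{proof}
By the theorem of Ornstein and Weiss~\cite{OW2}, the commutative shifts on
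$\Omega$ and $\Omega'$ are isomorphic if and only if
$h_{\mathrm{c}} (P) = h_{\mathrm{c}} (P')$. Also, $h_{\mathrm{q}} (P) = 0$ if
and only if $\bigotimes_G P$ is abelian. So we may assume that neither $P$ nor
$P'$ is abelian. By Proposition~\ref{P:Split}, the two tensor shifts are then
the product actions on $L^{\infty} (\Omega) \otimes M$ and
$L^{\infty} (\Omega') \otimes N$, where $M$ and $N$ carry Bernoulli shifts of
entropies $h_{\mathrm{q}} (P)$ and $h_{\mathrm{q}} (P')$.

If the invariants agree, these actions are conjugate by Theorem~\ref{T:Main}
and the commutative theorem. Conversely, a conjugacy identifies the centers
equivariantly, so $h_{\mathrm{c}} (P) = h_{\mathrm{c}} (P')$. After this
identification, it disintegrates into a measurable field of isomorphisms
$\Theta_{\omega} \colon M \to N$ as in Proposition~\ref{P:Mono}. Applying that
proposition to this field and to its inverse gives
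$h_{\mathrm{q}} (P) = h_{\mathrm{q}} (P')$.
\end{proof}

\end{document}
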